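\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.72,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{ex}[equation]{Example}

\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\lra}{\longrightarrow}
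\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\MIC}{MIC}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\title[A Lefschetz theorem for flat bundles with bounded slopes]{A Lefschetz theorem for flat bundles with bounded slopes and applications to moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Lefschetz hyperplane theorem for algebraic flat bundles with irregular singularities. Let $D$ be a simple normal crossing divisor in a smooth projective variety $X$, let $R$ be an effective $\bQ$-divisor supported on $D$, and let $Y$ be any smooth divisor transverse to $D$ such that $Y-R$ is ample. For flat bundles on $X\setminus D$ of arbitrary rank with slopes bounded by $R$, restriction to $Y$ preserves differential Galois groups, as well as De Rham cohomology in degrees less than $\dim Y$. If $\dim X\geq 3$, restriction is an equivalence of categories, also in families over a reduced base. The ampleness condition is optimal on projective space. As an application, we show that flat bundles with bounded slopes and prescribed formal type along a suitable curve form a closed locus in the moduli of connections on that curve.
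\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

This paper shows that, once the slopes at infinity are bounded, all the flat bundles on a smooth variety are detected by a single curve and classified by a single surface.

Let $X$ be a smooth connected projective variety of dimension $n\geq 2$ over an algebraically closed field $k$ of characteristic $0$. Let $D$ be a simple normal crossing divisor and put $U:=X\setminus D$. Over $\bC$, a general ample divisor $Y$ induces a map $\pi_1(Y\cap U)\to\pi_1(U)$ which is surjective, and bijective if $n\geq 3$ \cite{HL,GM}. By Deligne's Riemann--Hilbert correspondence \cite{Del}, this is a Lefschetz theorem for regular singular flat bundles. It does not extend to all flat bundles: if $Y\cap U$ is defined by a function $f$, the connection $d+df$ becomes trivial on $Y\cap U$. A Lefschetz theorem in the irregular setting must therefore compare the positivity of $Y$ with a bound on the irregularity.

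The same problem arises for wild ramification in positive characteristic. Kerz and Saito \cite{KS} solved it for the abelian fundamental group with modulus, and predicted a non-abelian version. The tame case is due to Esnault and Kindler \cite{EK}, and Hu and Teyssier \cite{HT25} obtained a non-abelian instance in the wild case. See \cite{Esn,ES} for the related question of Deligne.

For flat bundles, Mochizuki proved that a simple object stays simple on a general hypersurface whose degree is large in terms of this object \cite[\S13.2]{Moc11}. Hu and Teyssier \cite[\S8]{HT22} deduced that its differential Galois group is preserved by a very general such hypersurface. They also proved a \emph{Lefschetz recognition principle} \cite[\S7]{HT22}: flat bundles with bounded rank and irregularity are distinguished by their restrictions to a finite set of hyperplanes, whose size is polynomial in the bounds. Their motivation was the moduli space expected by Esnault and Langer, which should be of finite type and should embed as a closed subspace in a product of moduli spaces attached to hyperplane sections. The finite type property, in the form of boundedness, has since been established by Mochizuki \cite{Moc26}. These results involve a bound on the rank, or a section chosen in terms of the flat bundle, and they do not say which flat bundles on a section extend to $U$.

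We work with a bound on the slopes only. For a flat bundle $\cE$ on $U$ and a component $Z$ of $D$, let $r(Z,\cE)\in\bQ_{\geq 0}$ be the highest generic slope of $\cE$ along $Z$, also known as the Poincar\'e--Katz rank. Let $R$ be an effective $\bQ$-divisor supported on $D$. We say that $\cE$ has \emph{slopes bounded by $R$} if $\sum_Z r(Z,\cE)\cdot Z\leq R$. These flat bundles form a Tannakian category $\MIC^{\leq R}(X,D)$. Since the highest slope is at most the irregularity number, it contains the categories $\MIC_r(X,D,R)$ of \cite{HT22} for all $r$.

\begin{defin}\label{def_section}
A \emph{Lefschetz section} of $(X,D,R)$ is a smooth divisor $Y$ such that $D+Y$ is a simple normal crossing divisor and $Y-R$ is ample. A \emph{Lefschetz curve} is an intersection $C=Y_1\cap\dots\cap Y_{n-1}$ of Lefschetz sections such that $D+\sum Y_i$ is a simple normal crossing divisor. We put $Y^\circ:=Y\cap U$, $D_Y:=D|_Y$ and $R_Y:=R|_Y$, and similarly for $C$.
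\end{defin}

No genericity is required. In particular, $Y$ may contain turning points of the flat bundles under consideration. Our main result is the following.

\begin{thm}\label{main_intro}
Let $Y$ be a Lefschetz section of $(X,D,R)$. Then the restriction functor
$$
\MIC^{\leq R}(X,D)\lra \MIC^{\leq R_Y}(Y,D_Y)
$$
is fully faithful and its essential image is stable under subquotients. If $n\geq 3$, it is an equivalence of categories.
\end{thm}

In other words, the Tannakian group of $\MIC^{\leq R_Y}(Y,D_Y)$ surjects onto that of $\MIC^{\leq R}(X,D)$, and the two groups are isomorphic if $n\geq 3$. This is the non-abelian form of the theorem of Kerz and Saito, in the setting of flat bundles. On projective space, with $D$ a hyperplane, the condition on $Y$ is necessary (Example \ref{ex_sharp}). Iterating Theorem \ref{main_intro} gives a recognition principle which is independent of the rank.

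\begin{cor}\label{curve_intro}
Let $C$ be a Lefschetz curve. Then every object of $\MIC^{\leq R}(X,D)$ has the same differential Galois group as its restriction to $C^\circ$, and two objects are isomorphic if and only if their restrictions to $C^\circ$ are.
\end{cor}

The comparison extends to higher cohomology, in the classical range.

\begin{thm}\label{coho_intro}
Let $Y$ be a Lefschetz section of $(X,D,R)$ and let $\cE$ be an object of $\MIC^{\leq R}(X,D)$. Then the restriction map
$$
H^i(U,\DR\cE)\lra H^i(Y^\circ,\DR\cE|_{Y^\circ})
$$
is bijective for $i<n-1$ and injective for $i=n-1$.
\end{thm}

We now turn to moduli. A \emph{family} on $U$ over a $k$-scheme $S$ is a vector bundle on $U\times S$ with a flat connection relative to $S$. Its slopes are bounded by $R$ if those of all its fibres are.

\begin{thm}\label{family_intro}
Let $Y$ be a Lefschetz section of $(X,D,R)$ and let $S$ be a reduced noetherian $k$-scheme. Restriction is fully faithful from families on $U$ over $S$ with slopes bounded by $R$ to families on $Y^\circ$ over $S$ with slopes bounded by $R_Y$. A family lies in the essential image as soon as its fibres at the generic points of $S$ do. If $n\geq 3$, restriction is an equivalence.
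\end{thm}

Thus, over reduced bases, the moduli problem in any dimension is isomorphic to the moduli problem on a surface, and the latter maps to the moduli problem on a curve by a monomorphism whose image is stable under specialization. This image need not be closed, because exponents are only defined modulo integers (Example \ref{ex_conic}). It becomes closed once the exponents are normalized by means of Deligne--Malgrange lattices.

\begin{thm}\label{moduli_intro}
Assume that $R$ has integer coefficients and let $C$ be a Lefschetz curve. Let $S$ be a reduced $k$-scheme of finite type, and let $F$ be a vector bundle of rank $r$ on $C\times S$ with a relative connection $F\to F\otimes\Omega^1_C(D_C+R_C)$. Let $Z\subset S$ be the set of points $s$ such that $F_s|_{C^\circ}$ extends to a flat bundle on $U_{k(s)}$ with slopes bounded by $R$.
\begin{enumerate}
\item The set $Z$ is the union of an increasing sequence of closed subsets $Z_a$. Over each $Z_a$, with its reduced structure, $F|_{C^\circ}$ extends uniquely to a family on $U$ with slopes bounded by $R$.
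\item Assume that $k=\bC$. There is an integer $a$, independent of $S$ and $F$, such that $Z_a$ contains every closed point $s\in Z$ for which $F_s$ is the Deligne--Malgrange lattice. In particular, $Z$ is closed if this is the case for every closed point of $S$.
\end{enumerate}
\end{thm}

The last hypothesis holds for connections with prescribed formal type at the punctures, endowed with their Deligne--Malgrange lattices. Hence the flat bundles on $U$ with slopes bounded by $R$ and given formal type along $C$ form a closed locus in the corresponding De Rham moduli of the curve. This is a precise form of the closed immersion envisaged in \cite{HT22}. Part (2) relies on Mochizuki's boundedness theorem \cite{Moc26}, which is used nowhere else in the paper.

We now describe the method, assuming that $R$ has integer coefficients. Let $y$ and $x^R$ be local equations of $Y$ and $R$. The main tool is the dilatation $X'\to X$ obtained by adjoining $w=y/x^R$. The bound on the slopes implies that $\partial_w=x^R\partial_y$ acts without poles on a lattice. So a flat bundle on $Y^\circ$ propagates canonically to the formal neighbourhood of $Y$ in $X'$, across the divisor at infinity. The price is that the normal bundle of $Y$ shrinks to $\cO(Y-R)|_Y$. When $Y-R$ is ample, $X'$ is compactified by a single point and $Y$ is an ample divisor in the compactification, so formal objects can be algebraized. The remaining difficulty is that $X'$ does not contain the generic points of the support of $R$, so the construction gives no direct control on the slopes of the extension along $D$. We recover them by a global argument (Theorem \ref{slope_theorem}): a slope exceeding $R$ would produce a non-zero section of a negative line bundle on a component of $D$.

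Several ingredients come from elsewhere. Dilatations are the geometric means by which Abbes and Saito bound wild ramification \cite{AS}. Algebraization along an ample divisor is Grothendieck's method \cite{SGA2,Har70}, applied to tame coverings in \cite{EK}. Our treatment of subobjects is related to the theory of formal functions of Hironaka and Matsumura \cite{HM}. The second step of Theorem \ref{slope_theorem} is a convexity estimate of the kind familiar for radii of convergence \cite{Ked}.

The paper is organized as follows. Section \ref{sec_prep} collects facts on connections, lattices and coverings. Section \ref{sec_dil} introduces the dilatation. Section \ref{sec_max} attaches to every lattice on $Y$ its maximal extension to $X'$, and Section \ref{sec_slopes} bounds the slopes of this extension. Theorems \ref{main_intro} and \ref{family_intro} are proved in Section \ref{sec_lef}, Theorem \ref{coho_intro} in Section \ref{sec_coho}, and Theorem \ref{moduli_intro} in Section \ref{sec_moduli}.

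\section{Preparations on connections and lattices}\label{sec_prep}

\subsection{Conventions}
The varieties $X,D,Y$ are defined over $k$. The letter $B$ denotes a noetherian $k$-algebra, and $W_B:=W\times_k\Spec B$ for a $k$-scheme $W$. Connections on $W_B$ are flat and relative to $B$. We often drop the index $B$ when restricting a sheaf to $U$ or to $Y$. If $B$ is reduced, a $B$-module is \emph{torsion free} if the non-zero divisors of $B$ act injectively on it. The inclusions $U\to X$ and $Y^\circ\to Y$ are both denoted by $j$.

\subsection{Coherent sheaves with a connection}
The following lemma is classical, see \cite[8.9]{Katz}.

\begin{lem}\label{Taylor}
Let $A$ be a noetherian $\bQ$-algebra and let $M$ be a finitely generated $A[[w]]$-module with an $A$-linear operator $\nabla_w$ satisfying the Leibniz rule. Then $\Ker\nabla_w\to M/wM$ is bijective and $M=(\Ker\nabla_w)[[w]]$.
\end{lem}
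\begin{proof}
The operator $P=\sum_i(-w)^i\nabla_w^i/i!$ is a projector onto $\Ker\nabla_w$ with kernel $wM$, and every $\sigma\in M$ has the unique expansion $\sum_i w^iP(\nabla_w^i\sigma)/i!$.
\end{proof}

\begin{lem}\label{fibre}
Let $W$ be a smooth connected variety and let $u\in W(k)$. The functor sending a coherent sheaf $M$ with a connection on $W_B$ to the $B$-module $M_u:=M|_{\{u\}\times\Spec B}$ is exact and faithful. If $M_u$ is projective, then $M$ is a vector bundle.
\end{lem}
\begin{proof}
By Lemma \ref{Taylor}, the completion of $M$ along $\{u\}\times\Spec B$ is functorially isomorphic to $M_u[[t_1,\dots,t_{\dim W}]]$. This gives exactness. For every prime $b$ of $B$, the sheaf $M\otimes k(b)$ is a coherent sheaf with a connection on the smooth connected variety $W_{k(b)}$, so it is a vector bundle. If $M_u=0$, all these bundles vanish and $M=0$. This gives faithfulness. Finally, assume that $M_u$ is projective. For every ideal $I$ of $B$, the kernel of $I\otimes_BM\to M$ has zero fibre at $u$, so it vanishes. Thus $M$ is flat over $B$ with locally free fibres, hence locally free.
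\end{proof}

Taking $u\in Y^\circ(k)$, we see that a morphism of such sheaves on $U_B$ is zero, or is an isomorphism, as soon as its restriction to $Y^\circ_B$ is.

\subsection{Slopes and lattices}
In this subsection, $X$ may also be a curve. Let $K/k$ be a field extension and let $\cE$ be a flat bundle on $U_K$. Let $x$ be a local equation of a component $Z$ of $D$, and let $\kappa((x))$ be the completion of the function field along $Z_K$. By the Levelt--Turrittin theorem, over a finite extension of $\kappa((x))$ we have
\begin{equation}\label{LT}
\cE\simeq\bigoplus_\varphi \cE^\varphi\otimes\cR_\varphi,
\end{equation}
where $\cE^\varphi$ is the rank one connection $d+d\varphi$ and each $\cR_\varphi\neq 0$ has a lattice stable under logarithmic derivations. By definition, $r(Z,\cE)$ is the largest of $0$ and the numbers $-\ord_x\varphi$.

Assume that $R$ has integer coefficients. The sheaf
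$$
\cA:=T_X(-\log D)(-R)\subset T_X
$$
is stable under the Lie bracket. An \emph{$\cA$-module} on $X_B$ is a coherent sheaf with a flat $B$-linear action $\nabla$ of $\cA$ satisfying the Leibniz rule. The analogous sheaf for $(Y,D_Y,R_Y)$ is denoted by $\cA_Y$.

\begin{defin}
Let $\cE$ be a family on $U$ over $B$. An \emph{$R$-lattice} of $\cE$, or simply a \emph{lattice}, is a coherent subsheaf $F\subset j_*\cE$ stable under $\cA$ such that $F|_U=\cE$.
\end{defin}

If $F$ is a lattice, so is $F(cD)$ for every $c\in\bZ$.

\begin{lem}\label{lattice}
Let $\cE$ be a flat bundle on $U_K$.
\begin{enumerate}
\item The slopes of $\cE$ are bounded by $R$ if and only if $\cE$ has an $R$-lattice. In that case it has a reflexive one.
\item Let $F$ be an $R$-lattice and assume that the multiplicity $\rho$ of $Z$ in $R$ is positive. At the generic point of $Z$, the endomorphism of $F/xF$ induced by $x^\rho\nabla_{x\partial_x}$ is nilpotent if and only if $r(Z,\cE)<\rho$.
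\end{enumerate}
\end{lem}
\begin{proof}
Assume that the slopes are bounded by $R$. The direct sum of logarithmic lattices in \eqref{LT} is then stable under $\cA$. Its intersection with the generic fibre of $\cE$ is a stable lattice over the local ring of $Z_K$. The sections of $j_*\cE$ lying in these lattices for all $Z$ form a reflexive $R$-lattice.

For an integer $\rho\geq0$, consider the two conditions that the powers of $x^\rho\nabla_{x\partial_x}$ are bounded, and that they tend to $0$, for the $x$-adic topology. Both can be tested on any lattice of \eqref{LT}. On a summand where $\varphi$ has a pole of order $s>0$, the operator $\nabla_{x\partial_x}$ lowers the valuation by exactly $s$, and on the other summands it does not lower it. So the first condition is equivalent to $r(Z,\cE)\leq\rho$, which completes the proof of (1). If $\rho>0$, the second condition is equivalent to $r(Z,\cE)<\rho$. It is also equivalent to nilpotence on $F/xF$, since the operator acts in the same way on all the $x^iF/x^{i+1}F$.
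\end{proof}

\begin{lem}\label{lattice_family}
Let $\cE$ be a family on $U$ over $B$.
\begin{enumerate}
\item Every lattice of $\cE$ embeds in $M_B:=M\otimes_kB$ for some vector bundle $M$ on $X$.
\item Assume that $B$ is reduced and that the slopes of $\cE$ are bounded by $R$. Then $\cE$ has a lattice $F$, with an embedding $F\subset M_B$ as in $(1)$, such that $j_*\cE/F$ and $M_B/F$ are torsion free over $B$.
\end{enumerate}
\end{lem}
\begin{proof}
A twist of $\cE^\vee$ by an ample line bundle is globally generated. So $\cE$ is a subbundle of $M_B|_U$ for some vector bundle $M$ on $X$. A coherent subsheaf of $j_*\cE$ lies in $M(cD)_B$ for large $c$, whence (1).

For (2), let $K$ be the total ring of fractions of $B$, a finite product of fields. Choose a lattice $F_K$ of $\cE_K$, and twist $M$ so that $F_K\subset M_K$. Put $F:=j_*\cE\cap F_K$. It lies in $M(*D)_B\cap M_K=M_B$, so it is coherent, and it is a lattice. The quotient $j_*\cE/F$ is torsion free by construction. If $\sigma\in M_B$ and $t\sigma\in F$ for a non-zero divisor $t$, then $\sigma\in F_K$, and $\sigma|_U\in\cE$ because $\cE$ is a subbundle. Hence $\sigma\in F$.
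\end{proof}

\subsection{Kawamata coverings}\label{sec_Kaw}
Let $Y\neq\emptyset$ be a smooth divisor such that $D+Y$ has simple normal crossings. We use Kawamata's covering lemma \cite[Th.~1-1-1]{KMM} in the following form.

\begin{lem}\label{Kawamata}
Let $e\geq1$. There are a reduced divisor $H$ with ample components, such that $D+Y+H$ has simple normal crossings, and a finite Galois covering $\pi:\wt X\to X$ with $\wt X$ smooth and connected, which is obtained \'etale locally by extracting $e$-th roots of the equations of the components of $D+H$.
\end{lem}
\begin{proof}
Choose a line bundle $M$ such that $M^e(-D_i)$ is very ample for each component $D_i$ of $D$, and general members $H_{i1},\dots,H_{in}$ of its linear system. Using a rational trivialization of $M$, view the equations of the divisors $D_i+H_{il}$ as rational functions. Let $\wt X$ be the normalization of $X$ in the field generated by their $e$-th roots. At a point of $D_i$, one of the $H_{il}$ is absent. The local description follows.
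\end{proof}

Let $\Gamma$ be the Galois group of $\pi$, and let $\wt U,\wt D,\wt Y$ be the reduced inverse images of $U,D,Y$. The local description has the following consequences.
\begin{itemize}
\item The divisor $\wt Y=\pi^*Y$ is smooth and transverse to $\wt D$. If $Y$ is a Lefschetz section for $R$, then $\wt Y$ is one for $\pi^*R$.
\item Pull-back by $\pi$ multiplies slopes by $e$, both on $X$ and on $Y$. So $\cE$ has slopes bounded by $R$ if and only if $\pi^*\cE$ has slopes bounded by $\pi^*R$.
\item We have $(\pi_*\Omega^i_{\wt U})^\Gamma=\Omega^i_U$ for all $i$, and similarly on $Y^\circ$.
\end{itemize}
For suitable $e$, the divisor $\pi^*R$ has integer coefficients. Since a lattice restricts to a lattice on $\wt Y$, modulo torsion, it follows that restriction sends $\MIC^{\leq R}(X,D)$ to $\MIC^{\leq R_Y}(Y,D_Y)$.

\begin{lem}\label{descent}
Let $\wt\cE$ be a $\Gamma$-equivariant family on $\wt U$ over $B$ whose restriction to $\wt Y^\circ$ is equivariantly isomorphic to $\pi^*\cE_Y$, for a family $\cE_Y$ on $Y^\circ$. Then $\wt\cE=\pi^*\cE$ for a family $\cE$ on $U$ extending $\cE_Y$.
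\end{lem}
\begin{proof}
Let $\wt H$ be a component of $\pi^{-1}(H)$ and let $\gamma$ be in its inertia group. Then $\gamma$ acts on $\wt\cE|_{\wt H\cap\wt U}$ by a horizontal automorphism. The divisor $\pi(\wt H)$ is ample and transverse to $D+Y$, so $\wt H$ meets $\wt Y^\circ$. At a point of the intersection, $\gamma$ acts trivially. By Lemma \ref{fibre}, it acts trivially on $\wt\cE|_{\wt H\cap \wt U}$. The stabilizer of a geometric point of $\wt U$ is generated by such inertia groups, so it acts trivially on the fibre. Therefore $\cE:=(\pi_*\wt\cE)^\Gamma$ is a vector bundle with $\pi^*\cE=\wt\cE$. The connection descends because $(\pi_*\Omega^1_{\wt U})^\Gamma=\Omega^1_U$.
\end{proof}

\section{The dilatation attached to a Lefschetz section}\label{sec_dil}

In Sections \ref{sec_dil}, \ref{sec_max} and \ref{sec_slopes}, the divisor $R$ has integer coefficients and $Y$ is a Lefschetz section. We put $L:=\cO_X(Y-R)$. Note that $Y$ is not empty, since $-R$ is not ample.

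\subsection{Construction}\label{construction}
Let $s_Y$ and $s_R$ be the canonical sections of $\cO_X(Y)$ and $\cO_X(R)$. Let $w$ be the tautological section on the total space of $L$.

\begin{defin}
The \emph{dilatation} $p:X'\to X$ is the closed subscheme of the total space of $L$ defined by $w\cdot s_R=s_Y$.
\end{defin}

The map $p$ is affine. It is an isomorphism over $U$, and an open immersion over $X\setminus Y$. The zero locus of $w$ in $X'$ maps isomorphically onto $Y$, and we identify the two. We write $L$ for $p^*L$, so that $L=\cO_{X'}(Y)$. We put $D':=p^{-1}(D)$.

Near a point of $Y$, choose \'etale coordinates $(x_1,\dots,x_l,y,z_1,\dots,z_m)$ on $X$ such that $D$ is defined by $x_1\cdots x_l$ and $Y$ by $y$. Write $x^R=\prod x_i^{R_i}$ for the equation of $R$. Then $(x,w,z)$ are \'etale coordinates on $X'$, and $y=wx^R$. Hence $X'$ is smooth, $D'+Y$ has simple normal crossings, and $U=X'\setminus D'$ is dense in $X'$. In these coordinates, the vector fields $x^R\partial_y$ and $x_i\partial_{x_i}$ of $X$ become $\partial_w$ and $x_i\partial_{x_i}-R_iw\partial_w$. So $\cA':=p^*\cA$ is a subsheaf of $T_{X'}$, stable under the bracket, with local basis
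\begin{equation}\label{basis}
\partial_w,\qquad x^Rx_i\partial_{x_i}\quad(1\leq i\leq l),\qquad x^R\partial_{z_i}\quad(1\leq i\leq m).
\end{equation}
The vector fields in this list other than $\partial_w$ commute with $\partial_w$ and restrict to a basis of $\cA_Y$. We define $\cA'$-modules as before. An $\cA$-module pulls back to an $\cA'$-module, and an $\cA'$-module restricts to an $\cA_Y$-module.

\subsection{One point compactification}
Put $T:=\bigoplus_{m\geq0}H^0(X,L^m)$. Let $\Lambda$ be the image of the graded ring $T[w]$, with $\deg w=1$, in $\bigoplus_{m}H^0(X',L^m)$. Put $X^+:=\Proj\Lambda$.

\begin{lem}\label{cone}
The scheme $X^+$ is an integral projective variety containing $X'$ as an open subset, with at most one point in the complement. The sheaf $\cO(1)$ is an ample line bundle extending $L$, and the zero locus of $w$ in $X^+$ is $Y$. In particular $Y$ is connected.
\end{lem}
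\begin{proof}
Since $L$ is ample, $T$ is finitely generated and $X=\Proj T$. The projective cone $\Proj T[w]$ is the union of its vertex and of the total space of $L$. On the latter, $\cO(1)$ is the pull-back of $L$, and near the vertex it is trivialized by $w$. The scheme $X^+$ is the closure of $X'$ in this cone. The last claim is the connectedness of ample divisors in dimension at least $2$ \cite[III.7.9]{Har77}, applied to the normalization of $X^+$.
\end{proof}

For $f\in T$ homogeneous of positive degree, the affine open set $D_+(f)\subset X^+$ is $X'_f:=p^{-1}(X_f)$. The $X'_f$ with $f|_Y\neq0$ cover $X'$.

\subsection{Formal extension}
Let $\fY_B$ be the formal completion of $X'_B$ along $Y_B$.

\begin{prop}\label{formal}
Restriction to $Y_B$ is an equivalence from coherent $\cA'$-modules on $\fY_B$ to $\cA_Y$-modules on $Y_B$. If $F\mapsto\wh F$ denotes its inverse, then $w$ is injective on $\wh F$.
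\end{prop}
\begin{proof}
Both categories are defined locally on $Y$, so we may use coordinates. The ring of functions on $\fY_B$ is then $A[[w]]$, where $A$ is the ring of functions on $Y_B$, identified with $\Ker\partial_w$. By Lemma \ref{Taylor}, an $\cA'$-module has the form $F[[w]]$ with $F=\Ker\nabla_w$. The other elements of \eqref{basis} commute with $\partial_w$, so they act coefficientwise through an $\cA_Y$-module structure on $F$. Thus $F\mapsto F[[w]]$ is a quasi-inverse.
\end{proof}

The functor $F\mapsto\wh F$ is exact and commutes with base change in $B$. We put $F_\nu:=\wh F/w^\nu\wh F$. There are exact sequences
\begin{equation}\label{graded}
0\lra F\otimes L^{m-\nu}\lra F_{\nu+1}\otimes L^m\lra F_\nu\otimes L^m\lra0 .
\end{equation}

\section{The maximal extension of a lattice}\label{sec_max}

\subsection{Construction}
Let $F$ be a lattice of a family on $Y^\circ$ over $B$. We define a graded $\Lambda_B$-module by
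$$
N(F):=\bigoplus_{m\in\bZ}N(F)_m,\qquad N(F)_m:=H^0(\fY_B,\wh F\otimes L^m)=\varprojlim_\nu H^0(F_\nu\otimes L^m).
$$
Let $G(F)$ be the restriction to $X'_B$ of the associated sheaf on $X^+_B$. The functors $N$ and $G$ are left exact.

\begin{prop}\label{maximal}
The module $N(F)$ is finitely generated, and $G(F)$ is naturally an $\cA'$-module. There is a natural injective morphism of $\cA_Y$-modules
$$
\iota:G(F)|_Y\lra F.
$$
For every $\cA'$-module $G_0$, every morphism of $\cA_Y$-modules $G_0|_Y\to F$ has the form $\iota\circ\psi|_Y$ for a morphism $\psi:G_0\to G(F)$.
\end{prop}
\begin{proof}
Write $N=N(F)$. By Lemma \ref{lattice_family}(1) applied on $Y$, we have $H^0(F\otimes L^m)=0$ for $m\ll0$, since $\dim Y\geq1$. By \eqref{graded}, we get $N_m=0$ for $m\ll0$. Multiplication by $w$ yields an injection
\begin{equation}\label{NwN}
N/wN\hookrightarrow\bigoplus_mH^0(Y_B,F\otimes L^m).
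\end{equation}
The right-hand side is finitely generated over the noetherian ring $T_B$, because $L$ is ample. By the graded Nakayama lemma, $N$ is finitely generated. Passing to the associated sheaves in \eqref{NwN} gives $\iota$.

Let $f\in T_d$ with $d>0$ and $f|_Y\neq0$. As $Y$ is integral and $F$ is a lattice, $f$ acts injectively on $F$. By \eqref{graded}, the map
$$
\Gamma(X'_f,G(F))=N_{(f)}\lra\Gamma(\fY_B\cap X'_f,\wh F)
$$
is thus injective. We claim that its image is stable under $\Gamma(X'_f,\cA')$. A section of $\cA'$ on $X'_f$ has the form $\xi=\eta/f^a$ with $\eta\in H^0(X',\cA'\otimes L^{ad})$. For $\sigma\in N_{bd}$, we have
$$
\nabla_\xi\Big(\frac{\sigma}{f^b}\Big)=\frac{f\nabla_\eta\sigma-b\,\eta(f)\sigma}{f^{a+b+1}}.
$$
The numerator, computed in a local trivialization of $L$, does not depend on this trivialization. It is therefore an element of $N_{(a+b+1)d}$, which proves the claim. Hence $G(F)$ inherits from $\wh F$ an action of $\cA'$, for which $\iota$ is horizontal.

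Finally, by Proposition \ref{formal}, a morphism $G_0|_Y\to F$ extends to a morphism from the completion of $G_0$ to $\wh F$. This gives maps $H^0(X'_B,G_0\otimes L^m)\to N_m$. Localizing at the elements $f$ above, we obtain $\psi$.
\end{proof}

On $U$ we have $\cA'=T_U$. So $G(F)|_U$ is a coherent sheaf with a connection, and a flat bundle if $B$ is a field. Its rank is then at most that of $F$, with equality if and only if $\iota$ is an isomorphism on $Y^\circ$.

\begin{cor}\label{recover}
Let $\cE$ be a family on $U$ over $B$ which has a lattice, and let $F$ be any lattice of $\cE|_{Y^\circ}$. Then $\iota$ is an isomorphism on $Y^\circ$, and there is an isomorphism $\cE\simeq G(F)|_U$ whose restriction to $Y^\circ$ is $\iota^{-1}$.
\end{cor}
\begin{proof}
Let $F_X$ be a lattice of $\cE$. After twisting it by $\cO(-cD)$ with $c$ large, we may assume that $F_X|_Y$ maps into $F$. Proposition \ref{maximal} gives $\psi:p^*F_X\to G(F)$ such that $\iota\circ\psi$ is the identity on $Y^\circ$. Since $\iota$ is injective, $\iota$ and $\psi$ are isomorphisms on $Y^\circ$. By Lemma \ref{fibre}, $\psi$ is an isomorphism on $U$.
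\end{proof}

\subsection{Dimension at least three}

\begin{prop}\label{Leff}
Assume that $n\geq3$, that $B=K$ is a field and that $F$ is reflexive. Then $\iota$ is an isomorphism.
\end{prop}
\begin{proof}
Dualizing a presentation of $F^\vee$, we embed $F$ in a vector bundle $V$ on $Y_K$ such that $V/F$ embeds in a vector bundle. As $\dim Y\geq2$, Serre duality and Serre vanishing provide $\nu_0>0$ such that
$$
H^0(F\otimes L^{-\nu})=H^1(F\otimes L^{-\nu})=0\qquad\text{for }\nu\geq\nu_0 .
$$
For $m\geq0$, put $Q_m:=F_{m+\nu_0}\otimes L^m$. By \eqref{graded}, we have $N(F)_m=H^0(Q_m)$. Multiplication by $w$ gives exact sequences
$$
0\lra Q_{m-1}\lra Q_m\lra F\otimes L^m\lra0 .
$$
For large $m$ we have $H^1(F\otimes L^m)=0$, so $H^1(Q_{m-1})\to H^1(Q_m)$ is surjective. These spaces are finite dimensional, so the map is bijective for all large $m$. Hence \eqref{NwN} is surjective in large degrees, and $\iota$ is surjective.
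\end{proof}

\subsection{Specialization}

\begin{prop}\label{specialization}
Assume that $B$ is reduced, with total ring of fractions $K$. Let $\cE_Y$ be a family on $Y^\circ$ over $B$, with a lattice $F\subset M_B$ as in Lemma \ref{lattice_family}$(2)$. Assume that $\iota:G(F_K)|_Y\to F_K$ is an isomorphism on $Y^\circ_K$. Then $G(F)|_U$ is a family extending $\cE_Y$.
\end{prop}
\begin{proof}
We first show that $N(F)_m\otimes_BK\to N(F_K)_m$ is surjective. Let $(\sigma_\nu)_\nu$ be an element of $N(F_K)_m$, where $\sigma_\nu\in H^0(F_\nu\otimes L^m)\otimes_BK$. Choose $\nu_0$ such that $H^0(Y,M\otimes L^{m-\nu})=0$ for $\nu\geq\nu_0$. Since $M_B/F$ is torsion free, $F\otimes_BK/B$ embeds in $M\otimes_kK/B$. Therefore
$$
H^0(F\otimes L^{m-\nu}\otimes_BK/B)=0\qquad\text{for }\nu\geq\nu_0 .
$$
The sheaves $F_\nu$ are torsion free, so \eqref{graded} remains exact after tensoring with $K/B$. Thus the transition maps between the groups $H^0(F_\nu\otimes L^m\otimes_BK/B)$ are injective for $\nu\geq\nu_0$. After multiplication by a non-zero divisor of $B$, we may assume that $\sigma_{\nu_0}$ has zero image in this group. The same then holds for all the $\sigma_\nu$, which means that $(\sigma_\nu)_\nu$ comes from $N(F)_m$.

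Fix $u\in Y^\circ(k)$. Put $P:=G(F)_u$ and $P_0:=(\cE_Y)_u$. By Lemma \ref{fibre}, the map $\iota$ embeds $P$ in $P_0$. By the first paragraph and our assumption, $tP_0\subset P$ for some non-zero divisor $t\in B$. As $j_*\cE_Y/F$ is torsion free, $F/tF$ is a lattice of $\cE_Y/t\cE_Y$ over $B/tB$. Left exactness of $G$ gives an injection $G(F)/tG(F)\to G(F/tF)$. Taking fibres at $u$, and using the injectivity of $\iota$ for $F/tF$, we find that
$$
P/tP\lra G(F/tF)_u\lra P_0/tP_0
$$
is injective. Hence $tP_0=P\cap tP_0=tP$, and so $P=P_0$. By Lemma \ref{fibre}, the sheaf $G(F)|_U$ is a vector bundle and $\iota$ is an isomorphism on $Y^\circ_B$.
\end{proof}

\section{The slopes of the extension}\label{sec_slopes}

An $\cA'$-module on $X'$ is not a lattice on $X$, since the generic points of the support of $R$ are not in the image of $p$. The next theorem shows that it bounds the slopes along $D$ nevertheless.

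\begin{thm}\label{slope_theorem}
Let $K/k$ be a field extension and let $G$ be an $\cA'$-module on $X'_K$. Then the slopes of the flat bundle $\cE:=G|_U$ are bounded by $R$.
\end{thm}
\begin{proof}
We omit $K$ from the notation. Along a component of $D$ which is not in the support of $R$, the map $p$ is generically an isomorphism, so $\cE$ has slope $0$ there. Assume that the theorem fails. Then the smallest number $t$ such that the slopes of $\cE$ are bounded by $tR$ is a rational number $t>1$.

Let $\pi$ be a covering as in Lemma \ref{Kawamata}. The dilatation for $(\wt Y,\pi^*R)$ is $X'\times_X\wt X$. Logarithmic vector fields on $\wt X$ map to $\pi^*T_X(-\log D)$, so $G$ pulls back to a module of the same kind. This does not change $t$. We may thus assume that $tR$ has integer coefficients.

Choose a component $Z$ of $D$, of multiplicity $a>0$ in $R$, such that $r(Z,\cE)=\rho:=ta$. Let $F$ be a reflexive $tR$-lattice of $\cE$. If $x$ is a local equation of $Z$, the class of $x\partial_x$ in $T_X(-\log D)|_Z$ does not depend on the coordinates. Its action defines an $\cO_Z$-linear map
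$$
\theta:F|_Z\lra F|_Z\otimes\cO(tR).
$$
The sheaf $F$ is locally free outside a subset of codimension at least $3$ in $X$. So the traces of the powers of $\theta$ are global sections
$$
\tau_i:=\tr\theta^i\in H^0(Z,\cO(itR)),\qquad i\geq1.
$$
By Lemma \ref{lattice}(2), they do not all vanish. We will prove that
\begin{equation}\label{claim}
\tau_i\text{ vanishes to order at least }it\text{ along every component of }Y\cap Z.
\end{equation}
Granting this, choose $b\geq1$ such that $bt$ is an integer. Then $\tau_i^b$ comes from a section of $\cO(bit(R-Y))|_Z=L^{-bit}|_Z$. As $L$ is ample and $\dim Z\geq1$, we get $\tau_i=0$ for all $i$, a contradiction.

Let $\zeta$ be the generic point of a component of $Y\cap Z$. Choose coordinates $(x,y,z)$ near $\zeta$ as in \S\ref{construction}, so that $x^R=x^a$. The ring $\cO_{X,\zeta}$ is regular of dimension $2$, with parameters $x,y$, and $F_\zeta$ has a basis $\mathbf e$. Write
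$$
\nabla_{x\partial_x}\mathbf e=x^{-\rho}\,\mathbf e\,\Phi,\qquad \nabla_{\partial_y}\mathbf e=x^{-\rho}\,\mathbf e\,\Psi,
$$
where $\Phi$ and $\Psi$ are matrices over $\cO_{X,\zeta}$. A bar will denote reduction modulo $x$. Thus $\overline\Phi$ and $\overline\Psi$ are matrices over the discrete valuation ring $\cO_{Z,\zeta}$, and $\tau_i=\tr\overline\Phi{}^i$. We extend the valuation $\ord$ of this ring, normalized by $\ord y=1$, to an algebraic closure of its fraction field.

\medskip\noindent\emph{Step 1: the eigenvalues of $\overline\Phi$ have positive valuation.}
The image of $G|_Y$ is an $R_Y$-lattice of $\cE|_{Y^\circ}$. So the slopes of $\cE|_{Y^\circ}$ at $\zeta$ are at most $a<\rho$. By Lemma \ref{lattice}(2), applied to $F|_Y$ at $\zeta$, the matrix $\overline\Phi$ is nilpotent modulo $y$.

\medskip\noindent\emph{Step 2: the eigenvalues of $\overline\Psi$ have valuation at least $t-1$.}
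Let $v$ be the valuation attached to the component of $D'$ lying over $\zeta$. Since $y=wx^a$, it is the monomial valuation with $v(x)=1$ and $v(y)=a$. In particular
$$
a\cdot\ord\overline g\geq v(g)\qquad\text{for every }g\in\cO_{X,\zeta}.
$$
Define $\Psi_q$ by $(x^\rho\nabla_{\partial_y})^q\mathbf e=\mathbf e\,\Psi_q$. Then $\Psi_{q+1}=\Psi\Psi_q+x^\rho\partial_y\Psi_q$. So $\Psi_q$ has entries in $\cO_{X,\zeta}$ and $\overline{\Psi_q}=\overline\Psi{}^q$. The module $G$ provides a lattice over the valuation ring of $v$ which is stable under $\nabla_{\partial_w}=x^a\nabla_{\partial_y}$. It is commensurable with the lattice spanned by $\mathbf e$. Hence there is a constant $c$ such that the entries of $\Psi_q$ satisfy $v\geq q(\rho-a)-c$ for all $q$. The entries of $\overline\Psi{}^q$, and thus its eigenvalues, then satisfy $\ord\geq q(t-1)-c/a$. We conclude by letting $q$ tend to infinity.

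\medskip\noindent\emph{Step 3: the eigenvalues of $\overline\Phi$ have valuation at least $t$.}
Flatness of the connection reads
$$
[\Phi,\Psi]=x^\rho(\partial_y\Phi+\rho\Psi-x\partial_x\Psi).
$$
In particular $\overline\Phi$ and $\overline\Psi$ commute. Multiply this equation by $\Phi^{i-1}$ and take the trace. The left-hand side vanishes. Dividing by $x^\rho$ and reducing modulo $x$, we obtain
$$
\partial_y\tau_i=-i\rho\tr\big(\overline\Phi{}^{i-1}\overline\Psi\big).
$$
Let $\mu$ be the smallest valuation of an eigenvalue of $\overline\Phi$. It is finite since $\theta$ is not nilpotent, and positive by Step 1. Divide the eigenvalues by an element of valuation $\mu$. Their residue classes are not all zero, so one of their power sums is non-zero. This gives $i\geq1$ with $\ord\tau_i=i\mu>0$, and then $\ord\partial_y\tau_i=i\mu-1$. Triangularizing $\overline\Phi$ and $\overline\Psi$ simultaneously and using Step 2, we find
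$$
i\mu-1\geq(i-1)\mu+t-1 .
$$
Hence $\mu\geq t$. This implies \eqref{claim} and concludes the proof.
\end{proof}

\section{The Lefschetz theorem}\label{sec_lef}

From now on $R$ has rational coefficients, unless otherwise stated. Lefschetz sections are still connected, by Lemmas \ref{Kawamata} and \ref{cone}.

\subsection{The main theorem}
The following statement contains Theorems \ref{main_intro} and \ref{family_intro}.

\begin{thm}\label{main}
Let $Y$ be a Lefschetz section of $(X,D,R)$. Let $S$ be a reduced noetherian $k$-scheme and let $K/k$ be a field extension. All the flat bundles and families below are required to have slopes bounded by $R$ or $R_Y$.
\begin{enumerate}
\item Restriction to $Y^\circ$ is fully faithful on families over $S$.
\item If $\cE$ is a flat bundle on $U_K$, every flat subbundle of $\cE|_{Y^\circ}$ is the restriction of a flat subbundle of $\cE$.
\item If $n\geq3$, every flat bundle on $Y^\circ_K$ extends to $U_K$.
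\item A family on $Y^\circ$ over $S$ extends to $U$ if its fibres at the generic points of $S$ do.
\end{enumerate}
\end{thm}
\begin{proof}
Assertion (1) is local on $S$. Granting (1), so is (4). We may thus assume that $S=\Spec B$. We first treat the case where $R$ has integer coefficients.

(1) Faithfulness follows from Lemma \ref{fibre}. Let $\varphi:\cE_1|_{Y^\circ}\to\cE_2|_{Y^\circ}$ be a morphism. By Lemma \ref{lattice_family}, the families $\cE_1$ and $\cE_2$ have lattices. Choose lattices $F_i$ of $\cE_i|_{Y^\circ}$ with $\varphi(F_1)\subset F_2$. By Corollary \ref{recover}, the restriction to $U$ of $G(\varphi):G(F_1)\to G(F_2)$ is a morphism $\cE_1\to\cE_2$ extending $\varphi$.

(2) Let $\cE'\subset\cE|_{Y^\circ}$ be a flat subbundle and let $F$ be a lattice of $\cE|_{Y^\circ}$. Then $F':=F\cap j_*\cE'$ and $F'':=F/F'$ are lattices of $\cE'$ and of the quotient. The sequence
$$
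0\lra G(F')\lra G(F)\lra G(F'')
$$
is exact, and $G(F)|_U=\cE$. Therefore
$$
\rk G(F')\geq\rk\cE-\rk G(F'')\geq\rk\cE-\rk F''=\rk\cE' .
$$
So $G(F')|_U$ is a flat subbundle of $\cE$ with restriction $\cE'$.

(3) Choose a reflexive lattice $F$. By Proposition \ref{Leff}, the flat bundle $G(F)|_U$ is an extension. Its slopes are bounded by $R$ by Theorem \ref{slope_theorem}.

(4) Choose a lattice $F$ as in Lemma \ref{lattice_family}(2). Corollary \ref{recover}, applied at the generic points of $S$, shows that the hypothesis of Proposition \ref{specialization} is satisfied. So $G(F)|_U$ is a family extending the given one. Its fibre at $s\in S$ is the restriction to $U$ of the $\cA'$-module $G(F)\otimes k(s)$. By Theorem \ref{slope_theorem}, its slopes are bounded by $R$.

We now pass to general $R$. Choose $\pi$ as in Lemma \ref{Kawamata} such that $\pi^*R$ has integer coefficients. The theorem holds on $\wt X$. We have $\Hom(\cE_1,\cE_2)=\Hom(\pi^*\cE_1,\pi^*\cE_2)^\Gamma$, and similarly on $Y^\circ$. This gives (1). In (2), the subbundle $\pi^*\cE'$ extends to a subbundle of $\pi^*\cE$. This extension is unique by Lemma \ref{fibre}, so it is stable under $\Gamma$, and it descends by Lemma \ref{descent}. In (3) and (4), the pull-back of the given object extends to $\wt U$. By (1) on $\wt X$, its $\Gamma$-linearization extends as well. The extension descends by Lemma \ref{descent}, to an object with slopes bounded by $R$.
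\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{curve_intro}]
Each $Y_1\cap\dots\cap Y_{i+1}$ is a Lefschetz section of $Y_1\cap\dots\cap Y_i$. By Theorem \ref{main}, restriction to $C^\circ$ is fully faithful, and its essential image is stable under subquotients. For every object $\cE$, it thus induces an equivalence between the Tannakian categories generated by $\cE$ and by $\cE|_{C^\circ}$.
\end{proof}

In particular, an object of $\MIC^{\leq R}(X,D)$ is simple, or semisimple, if and only if its restriction to $C^\circ$ is. The extension part of the theorem has the following concrete consequence.

\begin{cor}
Let $Y_1,\dots,Y_c\subset\bP^n$ be smooth hypersurfaces which, together with the hyperplane at infinity, form a simple normal crossing divisor. Assume that $n-c\geq2$ and put $V:=\bA^n\cap Y_1\cap\dots\cap Y_c$. Let $s$ be a rational number with $0\leq s<\min\deg Y_i$. Then every flat bundle on $V$ with slopes at most $s$ extends uniquely to a flat bundle on $\bA^n$ with slopes at most $s$. In particular, its underlying vector bundle is trivial.
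\end{cor}
\begin{proof}
Apply Theorem \ref{main_intro} $c$ times, and then the Quillen--Suslin theorem.
\end{proof}

\subsection{Optimality}

\begin{ex}\label{ex_sharp}
Let $X=\bP^n$, let $D$ be the hyperplane at infinity, and let $Y$ be a smooth hypersurface of degree $d$ transverse to $D$, with affine equation $f$. The flat bundle $\cE^f$ is non-trivial of slope $d$, and it is trivial on $Y^\circ$. Hence restriction to $Y^\circ$ is fully faithful on $\MIC^{\leq sD}(X,D)$ if and only if $s<d$, that is, if and only if $Y-sD$ is ample.
\end{ex}

\begin{ex}
No finite set of hyperplanes recognizes flat bundles of all ranks. Let $\ell_1,\dots,\ell_q$ be equations of affine hyperplanes in $\bA^n$, and put $\ell_I:=\sum_{i\in I}\ell_i$ for $I\subset\{1,\dots,q\}$. Consider the flat bundles of slopes at most $1$
$$
\cE_0:=\bigoplus_{|I|\text{ even}}\cE^{\ell_I},\qquad\cE_1:=\bigoplus_{|I|\text{ odd}}\cE^{\ell_I}.
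$$
Adding or removing $i$ from $I$ shows that they are isomorphic on each hyperplane $\ell_i=0$. They are not isomorphic on $\bA^n$, since $\prod_i(1-[d\ell_i])$ is non-zero in the group ring of the torsion free group $k^n$. By contrast, any smooth quadric transverse to the hyperplane at infinity distinguishes all flat bundles of slopes less than $2$.
\end{ex}

\begin{ex}\label{ex_conic}
Let $k=\bC$, $X=\bP^2$ and $R=0$. Let $D$ be a smooth conic and let $Y$ be a transverse line. The map $\pi_1(Y^\circ)\to\pi_1(U)$ is the surjection $\bZ\to\bZ/2$. So the connection $d+\lambda\,dx/x$ on $Y^\circ\simeq\mathbb G_m$ extends to a regular singular flat bundle on $U$ if and only if $2\lambda\in\bZ$. Thus restriction is not an equivalence for $n=2$, and the set $Z$ of Theorem \ref{moduli_intro} is not closed in general.
\end{ex}

\section{The Lefschetz theorem for De Rham cohomology}\label{sec_coho}

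\subsection{Non-characteristic restriction}
In this subsection $k=\bC$ and $R$ has integer coefficients. By resolution of singularities, $X'$ is an open subset of a smooth projective variety $\overline X$ such that $\overline D:=\overline X\setminus U$ is a simple normal crossing divisor, and such that $X'\to X$ and $X'\to X^+$ extend to morphisms on $\overline X$. The inverse image of $X'\subset X^+$ in $\overline X$ is $X'$, and that of $U\subset X$ is $U$. Let $\overline\jmath:U\to\overline X$ be the inclusion.

\begin{lem}\label{nonchar}
Let $\cE$ be an object of $\MIC^{\leq R}(X,D)$. Then $Y\subset\overline X$ is non-characteristic for the holonomic module $\cM:=\overline\jmath_*\cE$.
\end{lem}
\begin{proof}
We work in coordinates near a point of $Y$. Let $F_X$ be a lattice of $\cE$. For $c$ large, $\cM$ is generated as a $\cD$-module by the image $G_0$ of $p^*F_X(cD)$. This image is stable under $\partial_w$. Since $[\partial_w,-]$ preserves the order filtration $\cD_{\leq i}$, each step of the good filtration $\cD_{\leq i}\cdot G_0$ is stable under $\partial_w$. So the symbol of $\partial_w$ vanishes on the characteristic variety of $\cM$. This symbol takes the value $1$ on $dw$, which spans the conormal bundle of $Y$.
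\end{proof}

\subsection{Proof of Theorem \ref{coho_intro}}
By \S\ref{sec_Kaw}, the De Rham cohomology of $\cE$ is the $\Gamma$-invariant part of that of $\pi^*\cE$, on $U$ and on $Y^\circ$. So we may assume that $R$ has integer coefficients. The data descend to a countable algebraically closed subfield, and De Rham cohomology commutes with field extensions. So we may also assume that $k=\bC$.

Put $\cM:=\overline\jmath_*\cE$. Its restriction $\cM|_Y$ is $j_*(\cE|_{Y^\circ})$. By GAGA \cite[II.6]{Del}, the map of Theorem \ref{coho_intro} identifies with
$$
H^i(\overline X{}^{\an},\DR\cM^{\an})\lra H^i(Y^{\an},\DR(\cM|_Y)^{\an}).
$$
By Lemma \ref{nonchar} and the Cauchy--Kowalevski--Kashiwara theorem \cite[\S4.3]{HTT}, the natural map $(\DR\cM^{\an})|_Y\to\DR(\cM|_Y)^{\an}$ is a quasi-isomorphism. We are left to study the map
\begin{equation}\label{topological}
H^i(\overline X{}^{\an},\DR\cM^{\an})\lra H^i(Y^{\an},(\DR\cM^{\an})|_Y).
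\end{equation}

Embed $X^+$ in a projective space $\bP$ by a power of $\cO(1)$. By Lemma \ref{cone}, there is a hyperplane $H$ with $H\cap X^+=Y$ as sets. Let $h:\overline X\to\bP$ be the induced map, and put
$$
\mathcal K:=Rh_*\DR\cM^{\an}[n].
$$
Since $h$ is proper, $\mathcal K$ is the shifted De Rham complex $\DR(h_+\cM)^{\an}[\dim\bP]$ \cite[\S4.7]{HTT}. Now $h_+\cM=(h\overline\jmath)_+\cE$, and $h\overline\jmath$ is an immersion. So the cohomology modules of $h_+\cM$ are holonomic and lie in non-negative degrees. By Kashiwara's perversity theorem \cite[\S4.6]{HTT}, the complex $\mathcal K$ lies in non-negative perverse degrees. As $\bP\setminus H$ is affine, Artin's vanishing theorem \cite[\S4.1]{BBD} gives
$$
H^i_c(\bP\setminus H,\mathcal K)=0\qquad\text{for }i<0 .
$$
Hence $H^{i-n}(\bP,\mathcal K)\to H^{i-n}(H,\mathcal K|_H)$ is bijective for $i<n-1$ and injective for $i=n-1$. Since $h^{-1}(H)=Y$, proper base change identifies this map with \eqref{topological}. \qed

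\section{Closed embedding in the moduli of a curve}\label{sec_moduli}

In this section $R$ has integer coefficients. By Theorem \ref{main}, extending a flat bundle or a family from $C^\circ$ to $U$ amounts to extending it to the open surface $Y_1\cap\dots\cap Y_{n-2}\cap U$. To prove Theorem \ref{moduli_intro}, we may therefore assume that $n=2$ and $C=Y$.

\subsection{Equations for the extendable locus}
Let $S$, $F$ and $Z$ be as in Theorem \ref{moduli_intro}. Each fibre $F_s$ is a lattice of its restriction to $C^\circ$. For an integer $a\geq0$, we put
$$
Z_a:=\{s\in S\mid\dim_{k(s)}N(F_s)_{m+a}\geq r\cdot\dim_k\Lambda_m\text{ for every }m\geq0\}.
$$

\begin{prop}\label{equations}
The $Z_a$ form an increasing sequence of closed subsets of $S$ with union $Z$.
\end{prop}
\begin{proof}
The sequence increases because $w$ is injective on $N(F_s)$. Fix $m$. For $\nu$ large, we have $H^0(F_s\otimes L^{m-\nu})=0$ for all $s\in S$. By \eqref{graded}, the dimension of $N(F_s)_m$ is then the minimum over large $\nu$ of the dimensions of $H^0((F_s)_\nu\otimes L^m)$. The sheaves $F_\nu$ are flat over $S$, with proper support, and their formation commutes with base change. So these dimensions are upper semi-continuous in $s$, and $Z_a$ is closed.

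By Corollary \ref{recover} and Theorem \ref{slope_theorem}, a point $s$ lies in $Z$ if and only if $G(F_s)$ has rank $r$. This rank is the rank of $N(F_s)$ over the domain $\Lambda_{k(s)}$, and it is at most $r$. If it equals $r$, then some $N(F_s)_a$ contains $r$ linearly independent elements, and $s\in Z_a$. Conversely, the leading coefficient of the Hilbert polynomial of $N(F_s)$ in degree $2$ is its rank times that of $\Lambda$. So the rank is $r$ if $s\in Z_a$.
\end{proof}

Part (1) of Theorem \ref{moduli_intro} follows from Proposition \ref{equations} and from Theorem \ref{main}(1) and (4).

\subsection{Deligne--Malgrange lattices}
We now assume that $k=\bC$. Let $\kappa/\bC$ be a field extension, and consider a differential module for $x\partial_x$ over $\kappa((x))$ whose formal exponents lie in $\bC$. In a decomposition \eqref{LT}, take the logarithmic lattices whose residues have eigenvalues with real part in $[0,1)$. The intersection of their direct sum with the original module is its \emph{Deligne--Malgrange lattice}. Its formation commutes with extensions of $\kappa$. For a flat bundle with good formal structure, the Deligne--Malgrange lattice of \cite{Mal} and \cite[\S2.7]{Moc11} induces this lattice at the generic points of the polar divisor.

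We use the following part of Mochizuki's boundedness theorem \cite[Th.~1.11]{Moc26}.

\begin{thm}[Mochizuki]\label{Mochizuki}
Let $(\overline X,\overline D)$ be a smooth connected complex projective variety with a simple normal crossing divisor, put $U=\overline X\setminus\overline D$, and let $r,e\geq1$ be integers. There are a complex variety $\cS$, a smooth projective $\cS$-scheme $\wh X$, an $\cS$-morphism $\rho:\wh X\to\cS\times\overline X$ which is an isomorphism over $\cS\times U$, and a coherent sheaf $\wh E$ on $\wh X$ with the following property. For every flat bundle $\cE$ on $U$ of rank at most $r$ with slopes bounded by $e\overline D$, there is $s\in\cS(\bC)$ such that $\cE$ has good formal structure on $\wh X_s$, with Deligne--Malgrange lattice $\wh E_s$.
\end{thm}

\begin{prop}\label{uniform}
There is an integer $a\geq0$ with the following property. Let $\cE$ be an object of rank $r$ of $\MIC^{\leq R}(X,D)$, and let $F$ be the Deligne--Malgrange lattice of $\cE|_{C^\circ}$. Then $N(F)_a$ contains $r$ elements which are linearly independent over $\Lambda$.
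\end{prop}
\begin{proof}
Let $(\overline X,\overline D)$ be as in Section \ref{sec_coho}. An $R$-lattice on $X$ pulls back to a lattice on $\overline X$ for the pull-back of $R$. So there is an integer $e$ such that all the objects of $\MIC^{\leq R}(X,D)$ have slopes bounded by $e\overline D$. We apply Theorem \ref{Mochizuki}. Replacing $\cS$ by the disjoint union of a finite affine open cover, we may assume that it is affine. Choose an ample line bundle $\cH$ on $\overline X$ such that $\rho_*\wh E\otimes\cH$ is globally generated. As $L$ is ample on $X'$, there are an integer $a\geq0$ and a non-zero section $g$ of $\cH^{-1}\otimes L^a$ on $X'$. We show that this integer works.

Let $\cE$ be given, and let $s$ be a corresponding point of $\cS$. The global sections of $\wh E_s\otimes\rho_s^*\cH$ generate $\cE\otimes\cH$ on $U$. Choose $r$ of them which form a basis at the generic point, and multiply them by $g$. We obtain linearly independent sections $\sigma_1,\dots,\sigma_r$ of $\cE\otimes L^a$ on $U$. The map $\rho_s$ is an isomorphism over the generic points of $D'$. So, in a local trivialization of $L$ on $X'$, the $\sigma_i$ lie in the Deligne--Malgrange lattice at these points.

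By Proposition \ref{maximal} and Corollary \ref{recover}, the $\sigma_i$ define linearly independent elements of $N(F(cD_C))_a$ for $c$ large. It remains to see that they lie in $\wh F\otimes L^a$. This can be checked after completion at each point $P$ of $C\cap D$. Let $(x,w)$ be coordinates on $X'$ at $P$, and let $\cE_P$ be the differential module over $\bC((x))$ induced by $\cE|_{C^\circ}$. By Proposition \ref{formal}, we have an isomorphism of connections
$$
\cE\otimes\bC[[x,w]][x^{-1}]\simeq\cE_P\otimes_{\bC((x))}\bC[[x,w]][x^{-1}],
$$
under which the completion of $\wh F$ is $F_P\otimes\bC[[x,w]]$. Extend scalars to $\bC((w))((x))$. This field contains both $\bC((x))$ and the completion of the function field of $X'$ along $x=0$. Deligne--Malgrange lattices commute with these two extensions of constants. Hence $\sigma_i$ lies in $F_P\otimes\bC((w))[[x]]$. Its coordinates in a basis of $F_P$ thus belong to
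$$
\bC[[x,w]][x^{-1}]\cap\bC((w))[[x]]=\bC[[x,w]],
$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli_intro}$(2)$]
Let $a$ be given by Proposition \ref{uniform}. If $s$ is a closed point of $Z$ such that $F_s$ is the Deligne--Malgrange lattice, then $\Lambda_m^{\oplus r}$ embeds in $N(F_s)_{m+a}$ for every $m$. So $s\in Z_a$. If $F_s$ is the Deligne--Malgrange lattice for every closed point $s$, then $Z_a$ contains all the closed points of every $Z_b$. Hence $Z=Z_a$ is closed.
\end{proof}

\end{document}
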